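\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\hh}{\mathcal H}
\newcommand{\vv}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\,{\rm d}}
\newcommand{\no}[1]{\|#1\|}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spec}{spec}

\begin{document}
\title{Translation invariant reproducing kernel Hilbert spaces and hereditary completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study hereditary completeness of the translates of a reproducing kernel on the integers or, equivalently, of the trigonometric system in $L^2(\T,w)$ with $w$ and $1/w$ integrable. We prove that it can fail, which answers a question attributed to Nikolski. The weight can be H\"older continuous of every order below one. It can also be continuous and in every Muckenhoupt class $A_p$, $p>2$, with $1/w$ in a prescribed Orlicz class and a mixed system of infinite codimension. The smoothness, Muckenhoupt and size conditions are all optimal.
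\end{abstract}

\section{Introduction}
A translation invariant reproducing kernel $K$ on an abelian group is determined by a measure on the dual group. Carmeli, De Vito, Toigo and Umanit\`a \cite{cdtu} showed that a scalar $\mathcal C_0$-kernel is universal exactly when this measure has full support. On the group $\Z$, a classical strengthening of this condition is that the measure has a density $w$ with
\begin{equation}\label{adm}
w\in L^1(\T),\qquad 1/w\in L^1(\T),
\end{equation}
see Kolmogorov \cite{kol}. The reproducing kernel Hilbert space $\hh_K$ then contains the point masses $\delta_t$. These are biorthogonal to the translates $K_t=K(\cdot,t)$, and both families are complete.

The question is whether completeness survives when the families are mixed, that is, whether
\begin{equation}\label{mixed}
\{K_t\mid t\in\La\}\cup\{\delta_t\mid t\notin\La\}
\end{equation}
is complete in $\hh_K$ for every $\La\subset\Z$. Equivalently, is every $f\in L^2(\T,w)$ a limit of trigonometric polynomials that use only the frequencies present in $f$? This property is called {\em hereditary completeness}, or spectral synthesis. Every linear summation method for Fourier series in $L^2(\T,w)$ implies it. We know the question from the folklore of the subject, where it is attributed to N.~K.~Nikolski, and we are not aware of an earlier answer.

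Hereditary completeness was related to invariant subspaces by Markus \cite{mar}. Abstract systems without it are studied in \cite{dns}, and \cite{bbby} is a survey. Baranov, Belov and Borichev \cite{bbb13} found a nonhereditarily complete system of nonharmonic exponentials on an interval and proved that the codimension is at most one in that setting. They later obtained infinite codimension in some de Branges spaces \cite{bbb15}. In those results the frequencies, or the nodes, are chosen as part of the construction, whereas here they are fixed. On the positive side, the trigonometric system is a basis of $L^2(\T,w)$ when $w$ is a Muckenhoupt $A_2$ weight \cite{hs,hmw}.

We show that the answer is negative, and we deal with three aspects of the problem:
\begin{itemize}
\item a formulation with no weight and no exponent;
\item the smoothness of the weight;
\item the size of the weight.
\end{itemize}

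The first part, Section~\ref{secdual}, gives an analogue of the $p$-independence in Theorem~1 of \cite{cdtu}. There, a failure of density is witnessed by an annihilating functional, and a measure is built from the functional. Density for all measures is thus independent of the exponent $p$. In our setting the weight is built from an annihilating pair of functions. The problem becomes whether two integrable functions with disjoint spectra and integrable product must be orthogonal. Both of our constructions produce such a pair and fit a weight to it.

In the second part, Section~\ref{secholder}, we give an explicit counterexample. The weight has five zeros, is smooth elsewhere, and is H\"older continuous of every order below one. No Lipschitz counterexample exists.

The third part, Section~\ref{secsize}, shows that almost every $\La$ gives a mixed system of infinite codimension for some continuous weight. This weight lies in $A_p$ for all $p>2$, and $1/w$ satisfies any prescribed integrability condition short of boundedness. We also prove that the distribution function of $w$ guarantees hereditary completeness only when $w$ and $1/w$ are both bounded. Section~\ref{secex} gives consequences for the Parseval formula and for stationary sequences.

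Our annihilating pairs are telescoping sums whose terms connect two consecutive frequency levels. This device is familiar from Enflo \cite{enf} and from Larson and Wogen \cite{lw}. It also appears in Example~8 of \cite{cdtu}, which separates universality from compact-universality. The products of rapidly dilated polynomials in Section~\ref{secsize} are a classical tool, used for instance in \cite{lo}.

\section{Background}
Here we fix the notation and translate the problem from kernels to weights.

\subsection{Notations and assumptions}
The circle $\T=\R/2\pi\Z$ carries the normalized Lebesgue measure, and $|E|$ is the measure of a set $E$. We put $e_k(\theta)=e^{ik\theta}$, and $\scal fg=\int f\overline g$ whenever $fg\in L^1$. For $f\in L^1$ we write $\hat f(k)=\scal f{e_k}$ and $\spec f=\{k\mid\hat f(k)\ne0\}$. A {\em polynomial} is a trigonometric polynomial. Intervals of frequencies are intervals of $\Z$.

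A weight $w\geq0$ is {\em admissible} if it satisfies \eqref{adm}. We set $\no f_w^2=\int|f|^2w$. For admissible $w$, the spaces $L^2(w)$ and $L^2(1/w)$ contain the bounded functions, embed continuously in $L^1$, and are dual to each other under $\scal\cdot\cdot$.

For $1<p<\infty$, a weight belongs to $A_p$ if
\[
\sup_I\Big(\frac1{|I|}\int_Iw\Big)\Big(\frac1{|I|}\int_Iw^{-1/(p-1)}\Big)^{p-1}<\infty,
\]
where $I$ runs over the arcs. By the H\"older inequality these classes increase with $p$ and are stable under weighted geometric means.

If $F\ge0$ and $\psi$ are real continuous functions on $\T$, and $G$ is bounded and piecewise continuous, then
\begin{equation}\label{equi}
\int F(\theta)\,G(\la\theta+\psi(\theta))\longrightarrow\int F\int G\qquad(\la\in\N,\ \la\to\infty).
\end{equation}
For polynomial $G$ this is the Riemann--Lebesgue lemma. The general case follows by squeezing a real $G$ between two polynomials with close integrals.

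\subsection{Translation invariant kernels on the integers}
To an admissible weight we associate the kernel $K(x,t)=\hat w(x-t)$ on $\Z$. By Propositions~13 and~16 of \cite{cdtu}, $K$ is a universal $\mathcal C_0$-kernel and the feature operator
\[
W:L^2(w)\to\hh_K,\qquad (Wf)(x)=\widehat{fw}(x),
\]
is a surjective partial isometry. It is injective, hence unitary. Moreover $We_t=K_t$ and $W(e_t/w)=\delta_t$.

For $\La\subset\Z$, let $H(\La)$ be the closed span of $\{e_t\mid t\in\La\}$ in $L^2(w)$, and let
\[
L^2_\La(w)=\{f\in L^2(w)\mid\spec f\subset\La\}.
\]
Then $W$ maps $L^2_\La(w)\ominus H(\La)$ onto the orthogonal complement of \eqref{mixed}.

\begin{definition}
The {\em defect} of $\La$ is $\Delta(w,\La)=\dim L^2_\La(w)/H(\La)$. The weight $w$ is {\em hereditarily complete} if every $\La\subset\Z$ has defect zero.
\end{definition}

\subsection{Trivial examples}
Two known positive cases mark the limits of what a counterexample can achieve.

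\begin{example}\label{positive}
Every $A_2$ weight and every admissible Lipschitz weight is hereditarily complete.
\end{example}
\begin{proof}
If $w\in A_2$, the symmetric Fourier sums of each $f\in L^2(w)$ converge to $f$ in $L^2(w)$, see \cite{hmw}. A Lipschitz weight with a zero has $1/w\notin L^1$. So an admissible one is bounded below, and lies in $A_2$.
\end{proof}

\section{Hereditary completeness and duality}\label{secdual}
We begin by expressing the defect through annihilating functionals.

\begin{lemma}\label{pairs}
Let $w$ be admissible. Then $\Delta(w,\La)\ge N$ if and only if there are $f_1,\dots,f_N\in L^2_\La(w)$ and $g_1,\dots,g_N\in L^2_{\Z\setminus\La}(1/w)$ such that the matrix $(\scal{f_i}{g_j})$ is invertible. In particular, $\Delta(w,\La)=\Delta(1/w,\Z\setminus\La)$.
\end{lemma}
\begin{proof}
The annihilator of $H(\La)$ is $L^2_{\Z\setminus\La}(1/w)$, so the first claim follows from the Hahn--Banach theorem. The resulting condition is symmetric in the two families.
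\end{proof}

The matrix in Lemma~\ref{pairs} does not involve $w$. This leads to the analogue of Theorem~1 of \cite{cdtu}. For $1<p<\infty$ with conjugate exponent $p'$, we call $w$ {\em $p$-admissible} if $w$ and $w^{1-p'}$ are integrable.

\begin{theorem}\label{duality}
For $\La\subset\Z$ and $1<p<\infty$, the three conditions below are equivalent.
\begin{itemize}
\item[{\rm (a)}] $\Delta(w,\La)=0$ for every admissible $w$.
\item[{\rm (b)}] If $f,g,fg\in L^1$, $\spec f\subset\La$ and $\spec g\subset\Z\setminus\La$, then $\scal fg=0$.
\item[{\rm (c)}] For every $p$-admissible $w$, each $f\in L^p(w)$ with spectrum in $\La$ is a limit in $L^p(w)$ of polynomials with spectrum in $\La$.
\end{itemize}
\end{theorem}
\begin{proof}
Condition (a) is (c) with $p=2$, so it suffices to compare (b) and (c). The dual of $L^p(w)$ is $L^{p'}(w^{1-p'})$, and both spaces lie in $L^1$. Hence (b) implies (c) by the Hahn--Banach theorem.

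Conversely, given $f$ and $g$ as in (b), put
\[
w=(1+|g|)(1+|f|)^{1-p}.
\]
Each of $w$, $w^{1-p'}$, $|f|^pw$ and $|g|^{p'}w^{1-p'}$ is at most $(1+|f|)(1+|g|)$, which is integrable. Thus $w$ is $p$-admissible and $\scal\cdot g$ is a bounded functional on $L^p(w)$. It vanishes on the polynomials with spectrum in $\La$, and so, by (c), on $f$.
\end{proof}

\section{Smoothness of the weight and hereditary completeness}\label{secholder}
The next theorem settles the problem. By Example~\ref{positive}, its range of H\"older exponents cannot be enlarged.

\begin{theorem}\label{holder}
There is an admissible weight which is not hereditarily complete, is positive and $C^\infty$ outside five points, and is H\"older continuous of every order $\beta<1$. Its kernel satisfies $\sum_t|K(t,0)|<\infty$.
\end{theorem}
\begin{proof}
{\em The algebraic identity.} Let $T\varphi(\theta)=\varphi(\theta+2\pi/5)$, so that $T^5=1$. A polynomial $U$ in $T$ is a Fourier multiplier with a $5$-periodic symbol $U(k)$. Let
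\[
c_n=\tfrac12\big((-1)^n\sqrt5-1\big),\qquad\rho=c_0/c_1,\qquad R=1/|\rho|\in(2,3).
\]
For $i\ge0$ put $\alpha_{2i}=\rho^i$, $\alpha_{2i+1}=\rho^{i+1}$, $\gamma_{2i}=\rho^{-i}$ and $\gamma_{2i+1}=-\rho^{-i}$. Define
\[
U_n=\alpha_n(T+T^{-1}-c_n),\qquad X_n=\gamma_n(1+c_nT-c_nT^2-T^3).
\]
Since $c_n^2+c_n=1$ and $T^4=T^{-1}$, multiplying out gives
\begin{equation}\label{UX}
U_nX_n=0.
\end{equation}

{\em The pair.} Let $N(x)=2^{100x^2}$, let $S_n$ be the set of integers $k$ with $N(n)\le k<6N(n)$, and put
\[
J_n=\frac1{5N(n)}\sum_{k\in S_n}e_k .
\]
Let $V_n$ be the de la Vall\'ee Poussin kernel with $\hat V_n(k)=1$ for $|k|\le N(n+\frac12)$ and $\hat V_n(k)=0$ for $|k|\ge2N(n+\frac12)$. Thus $\hat V_n$ equals $1$ on $S_j$ for $j\le n$, and $0$ on $S_j$ for $j>n$. Set
\[
f=\sum_{n\ge0}(U_n-U_{n+1})V_n,\qquad g=\sum_{n\ge0}X_nJ_n .
\]
Both series converge absolutely in $L^1$, because $\no{V_n}_1\le3$ and $\no{J_n}_2\le N(n)^{-1/2}$. The spectrum of $g$ lies in $\bigcup_jS_j$. For $k\in S_j$ we have $\hat f(k)=U_j(k)$ and $\hat g(k)=X_j(k)/(5N(j))$. By \eqref{UX}, the spectra of $f$ and $g$ are disjoint.

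Collecting the powers of $T$, we obtain
\begin{equation}\label{collect}
f=f_0+(T+T^4)f_1,\qquad g=(1-T^3)g_0+(T-T^2)g_1,
\end{equation}
where
\begin{align*}
f_0&=(\rho-1)c_0\sum_{i\ge0}\rho^iV_{2i+1},& g_0&=\sum_{i\ge0}\rho^{-i}(J_{2i}-J_{2i+1}),\\
f_1&=(1-\rho)\sum_{i\ge0}\rho^iV_{2i},& g_1&=c_0J_0-c_1\sum_{i\ge0}\rho^{-i}(J_{2i+1}-J_{2i+2}).
\end{align*}
So $f_j$ involves the $V_n$ with $n+j$ odd, and $g_j$ involves the differences $J_n-J_{n+1}$ with $n+j$ even. These are concentrated at different distances from the origin, and the weight will exploit this.

{\em The weight.} For $0<|\theta|\le1/10$ define $x>0$ by $|\theta|=1/N(x)$. The measure $\de\theta/|\theta|$ becomes a constant multiple of $x\de x$. Fix a smooth $2$-periodic function $\sigma:\R\to[\frac12,2]$ with
\[
\sigma=2\ \text{ on }[-\tfrac18,\tfrac98],\qquad\sigma=\tfrac12\ \text{ on }[\tfrac{11}8,\tfrac{13}8],
\]
and put $w_j(\theta)=|\theta|R^{x\sigma(x+j)}$ for $j=0,1$, with $w_j(0)=0$. Choose $w$ positive and smooth outside the multiples of $2\pi/5$, such that for $|\theta|\le1/10$
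\[
w(\theta-2\pi s/5)=\begin{cases}w_0(\theta)&\text{if }s=0,3,\\ w_1(\theta)&\text{if }s=1,2,4.\end{cases}
\]
This weight is admissible, since $\int_0^\infty xR^{-x/2}\de x<\infty$. For every $\beta<1$ we have $|w_j'(\theta)|\le CR^{2x}\le C_\beta|\theta|^{\beta-1}$, which gives the H\"older continuity. By Bernstein's theorem \cite{zyg}, H\"older continuity of an order above $\frac12$ implies $\hat w\in\ell^1$.

{\em The norms.} If $y\ge0$ and $|x-y|\ge\frac18$, then
\begin{equation}\label{tail}
\min\Big\{N(y)|\theta|,\frac1{N(y)|\theta|}\Big\}^2=2^{-200|x^2-y^2|}\le2^{-25(x+y)}.
\end{equation}
With $L=N(n+\frac12)$, the usual bound for the Fej\'er kernel gives
\[
|\theta V_n(\theta)|\le C\min\{L|\theta|,(L|\theta|)^{-1}\}.
\]
If $n+j$ is odd, then $\sigma(x+j)=\frac12$ for $|x-n-\frac12|\le\frac18$. Using \eqref{tail} for the other values of $x$, we find
\begin{equation}\label{Vest}
\begin{split}
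\int_{|\theta|\le1/10}|V_n|^2w_j&\le C(n+1)R^{n/2}+C\int_0^\infty2^{-25(x+n)}R^{2x}x\de x\\
&\le C'(n+1)R^{n/2}.
\end{split}
\end{equation}
The bounds $|J_n|\le\min\{1,C/(N(n)|\theta|)\}$ and $|J_n-1|\le6N(n)|\theta|$ give
\[
|J_n-J_{n+1}|\le C\min\{1,\ (N(n)|\theta|)^{-1},\ N(n+1)|\theta|\}.
\]
If $n+j$ is even, then $\sigma(x+j)=2$ for $n-\frac18\le x\le n+\frac98$. Using \eqref{tail} again,
\begin{equation}\label{Jest}
\int_{|\theta|\le1/10}\frac{|J_n-J_{n+1}|^2}{w_j}\le C(n+1)R^{-2n}+C2^{-25n}\le C'(n+1)R^{-2n}.
\end{equation}
For $1/10\le|\theta|\le\pi$, both $V_n$ and $J_n-J_{n+1}$ are $O(1/N(n))$. Their coefficients in \eqref{collect} are $O(R^{-n/2})$ and $O(R^{n/2})$ respectively. By \eqref{Vest} and \eqref{Jest}, the series for $f$ converges absolutely in $L^2(w)$, and the regrouped series for $g$ converges absolutely in $L^2(1/w)$.

{\em The pairing.} Let $f^{(m)}=\sum_{n<m}(U_n-U_{n+1})V_n$. Its Fourier coefficients on $S_j$ are $U_j(k)-U_m(k)$ if $j<m$, and $0$ otherwise. Each $S_j$ is equidistributed modulo $5$, so \eqref{UX} yields
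\[
\scal{f^{(m)}}g=-\sum_{j<m}\frac15\sum_{k=0}^4U_m(k)\overline{X_j(k)}=-\alpha_m\sum_{j<m}\gamma_j(c_j-c_m).
\]
For $m=2i$ this equals $(c_1-c_0)(\rho+\dots+\rho^i)$. Since $f^{(m)}\to f$ in $L^2(w)$,
\[
\scal fg=(c_1-c_0)\frac\rho{1-\rho}=c_0\ne0 .
\]
Lemma~\ref{pairs} shows that $\La=\spec f$ has positive defect.
\end{proof}

\section{Size of the weight and hereditary completeness}\label{secsize}
In Theorem~\ref{holder} the function $1/w$ is barely integrable. We now make it as close to bounded as we please. The construction works for the following sets of frequencies.

\begin{definition}
A set $\La\subset\Z$ is {\em generic} if, for all positive integers $d,M,L$ and all sets $\La_j\subset[-M,M]$, $0<|j|\le d$, there are infinitely many $\la\in L\N$ such that
\[
(\La-j\la)\cap[-M,M]=\La_j\qquad\text{for }0<|j|\le d.
\]
\end{definition}

A set chosen by fair coin tossing is almost surely generic. Indeed, there are countably many requirements. Along a rapidly increasing sequence of values of $\la$, each of them gives independent events of equal positive probability.

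\subsection{Moving a pair to high frequencies}
Put $Q(\theta)=1+\cos\theta$. A {\em profile} is a piecewise continuous function $v$ on $\T$ with $\inf v>0$ and $Q^2/4\le v\le1$.

\begin{lemma}\label{P}
For every profile $v$ there is a polynomial $P$ with
\[
\hat P(0)=1,\qquad\scal PQ=0,\qquad\no P_v^2\le100\Big(\int1/v\Big)^{-1}.
\]
\end{lemma}
\begin{proof}
Let $I=\int1/v$. The function $1/(Iv)$ has mean $1$ and norm $I^{-1/2}$ in $L^2(v)$. So one of its Fej\'er means $P_0$ satisfies $\no{P_0}_v\le2I^{-1/2}$. As $\no Q_{1/v}\le2$, we have $|\scal{P_0}Q|\le4I^{-1/2}$. Take $P=P_0-2\scal{P_0}Q\cos\theta$.
\end{proof}

For a function $s$ with summable Fourier coefficients we write $s^\sharp=\sum_k|\hat s(k)|e_k$. The next lemma finds unimodular functions that become small in $L^1$ after a change of signs in their coefficients.

\begin{lemma}\label{signs}
Let $d,L\ge1$ be integers and $\eta>0$. There are a real polynomial $\psi$ and polynomials $s_j$, $0<|j|\le d$, with real Fourier coefficients and spectrum in $L\Z$, such that
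\[
\no{s_j}_2\le1,\qquad\no{s_j-e^{ij\psi}}_\infty\le\eta,\qquad\no{s_j^\sharp}_1\le\eta^2 .
\]
\end{lemma}
\begin{proof}
The function $F_j(\theta)=e^{ij\sin\theta}$ has real summable Fourier coefficients, at least two of them nonzero. Hence $\no{F_j^\sharp}_2=1$ and $F_j^\sharp(0)>1$. So $|F_j^\sharp|$ is not constant, and $\no{F_j^\sharp}_1<1$.

Choose $m$ with $\no{F_j^\sharp}_1^m<\eta^2$ for all $j$. Then choose Fourier sums $t_j$ of $F_j$ with $\no{t_j^\sharp}_1^m<\eta^2$ and $(1+\no{t_j-F_j}_\infty)^m\le1+\eta$. For $\mu_1,\dots,\mu_m\in L\N$ set
\[
s_j(\theta)=\prod_{l=1}^mt_j(\mu_l\theta),\qquad\psi(\theta)=\sum_{l=1}^m\sin\mu_l\theta .
\]
The uniform estimate holds for any choice of the $\mu_l$. If they increase fast enough, no two frequencies coincide when the product is expanded. Then $\no{s_j}_2=\no{t_j}_2^m\le1$ and $s_j^\sharp=\prod_lt_j^\sharp(\mu_l\theta)$. By \eqref{equi} we can also make $\no{s_j^\sharp}_1$ arbitrarily close to $\no{t_j^\sharp}_1^m$.
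\end{proof}

A {\em phase} is a map $\phi(\theta)=\la\theta+\psi(\theta)$ of $\T$, where $\la$ is a positive integer, $\psi$ is a real polynomial, and $\la/2\le\phi'\le2\la$. Its {\em periods} are the closed arcs between consecutive points of $\phi^{-1}(0)$.

The following lemma is the inductive step. It replaces a pair $(p,q)$ by a pair that lives on a much smaller set and has nearly the same scalar product.

\begin{lemma}\label{step}
Let $\La$ be generic, and let $v$ and $P$ be as in Lemma~$\ref P$. Let $p,q$ be continuous functions vanishing outside a closed set $E$. Given $M\in\N$ and $\eps>0$, there are polynomials $k,h,k',h'$, a closed set $E_+\subset E$, continuous functions $p_+,q_+$ vanishing outside $E_+$, a phase $\phi$, and a union $D\subset E\setminus E_+$ of periods of $\phi$, with these properties.
\begin{itemize}
\item[{\rm (i)}] The spectra of $k,h,k',h'$ do not meet $[-3M,3M]$, and
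\[
\spec(k+h)+[-M,M]\subset\La,\qquad\spec(k'+h')+[-M,M]\subset\Z\setminus\La .
\]
\item[{\rm (ii)}] $\no{k-p\,(P\circ\phi-1)}_\infty\le\eps$ and $\no{k'-q\,(Q\circ\phi-1)}_\infty\le\eps$.
\item[{\rm (iii)}] $\no{h-p_+}_2\le\eps$, $\no{h'-q_+}_2\le\eps$ and $|E_+|\le\eps$.
\item[{\rm (iv)}] $|\scal{p_+}{q_+}-\scal pq|\le\eps$, and
\[
\no{p_+}_2\le\no p_2\no P_2+\eps,\qquad\no{q_+}_2\le\no q_2/\sqrt2+\eps .
\]
\item[{\rm (v)}] Every weight $u\le1$ that equals $v\circ\phi$ on $D$ satisfies
\[
\no{p\,(P\circ\phi)}_u^2\le\no p_2^2\no P_v^2+\eps .
\]
\end{itemize}
\end{lemma}
\begin{proof}
Let $\eta>0$. We write $o(1)$ for quantities that tend to $0$ with $\eta$, uniformly in the later choices. Take polynomials $\tilde p,\tilde q$ within $\eta$ of $p,q$ in the uniform norm, and let $M'$ bound their degrees. Let $d$ be the degree of $P$; it is positive because $\scal PQ=0$. Apply Lemma~\ref{signs} with $L=2M'+3M+1$.

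Let $\la\in L\N$ be so large that $\phi=\la\theta+\psi$ is a phase, and that the sets $j\la+\spec s_j$ are pairwise disjoint and avoid $0$. The blocks
\[
j\la+\nu+[-M-M',M+M'],\qquad\nu\in\spec s_j,
\]
are then pairwise disjoint. Since $\La$ is generic, there are arbitrarily large such $\la$ for which each block lies in $\La$ if $\hat s_j(\nu)>0$, and in $\Z\setminus\La$ if $\hat s_j(\nu)<0$. We consider only these values of $\la$. With sums over $0<|j|\le d$, define
\begin{align*}
k&=\tilde p\sum\hat P(j)e_{j\la}s_j,& r&=\sum\hat P(j)e_{j\la}s_j^\sharp,& h&=\tilde p\,r,\\
k'&=\tilde q\sum\hat Q(j)e_{j\la}s_j,& r'&=-\sum\hat Q(j)e_{j\la}s_j^\sharp,& h'&=\tilde q\,r'.
\end{align*}
The polynomial $s_j+s_j^\sharp$ keeps only the frequencies where $\hat s_j>0$, and $s_j-s_j^\sharp$ only those where $\hat s_j<0$. Together with $L-M'>3M$, this proves (i). The norms in (ii) are $o(1)$ by Lemma~\ref{signs}.

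By orthogonality, $\no r_2\le\no P_2$ and $\no{r'}_2\le\no{Q-1}_2=1/\sqrt2$. Since $\hat P(0)=\hat Q(0)=1$ and $\scal PQ=0$,
\[
\scal r{r'}=-\sum_{j\ne0}\hat P(j)\hat Q(j)\no{s_j}_2^2=1+o(1).
\]
The spectra of $r$ and $r'$ lie in $L\Z$, and $L>2M'$. Therefore
\begin{equation}\label{product}
\no h_2=\no{\tilde p}_2\no r_2,\qquad\no{h'}_2=\no{\tilde q}_2\no{r'}_2,\qquad\scal h{h'}=\scal{\tilde p}{\tilde q}\scal r{r'}.
\end{equation}

The function $S=\sum_j|s_j^\sharp|$ does not depend on $\la$. Put $E_+=E\cap\{S\ge\eta\}$, so that $|E_+|\le2d\eta$. Let $\chi:\T\to[0,1]$ be continuous, equal to $0$ where $S\le\eta$ and to $1$ where $S\ge2\eta$. Set $p_+=\chi pr$ and $q_+=\chi qr'$. Then
\[
h-p_+=(\tilde p-p)r+p(1-\chi)r,\qquad|(1-\chi)r|\le2\eta\max_j|\hat P(j)| .
\]
So $\no{h-p_+}_2=o(1)$, and likewise $\no{h'-q_+}_2=o(1)$. For small $\eta$ this gives (iii) and, by \eqref{product}, also (iv).

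Finally, let $D$ be the union of the periods contained in the open set $O=\{p\ne0\}\setminus E_+$. For $u$ as in (v),
\[
\no{p\,(P\circ\phi)}_u^2\le\int|p|^2\,(|P|^2v)\circ\phi+\no p_\infty^2\no P_\infty^2\big(|E_+|+|O\setminus D|\big).
\]
Fix $\eta$ small and let $\la\to\infty$. The integral tends to $\no p_2^2\no P_v^2$ by \eqref{equi}. Also $|O\setminus D|\to0$, because $O$ is fixed and the periods shrink. This proves (v).
\end{proof}

\subsection{Infinite defect}
We now iterate Lemma~\ref{step}.

\begin{proposition}\label{iterate}
Let $\La$ be generic. Let $\vv$ be a family of profiles with $\sup_{v\in\vv}\int1/v=\infty$, and let $\delta:\vv\to(0,1)$ be any function. There are profiles $v_n\in\vv$, nonempty closed sets $E_0\supset E_1\supset\cdots$ with $|E_n|\le2^{-n}\delta(v_n)$, phases $\phi_n$, and unions $D_n\subset E_n\setminus E_{n+1}$ of periods of $\phi_n$, such that the weight
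\[
u=v_n\circ\phi_n\ \text{ on }D_n,\qquad u=1\ \text{ outside }\textstyle\bigcup_nD_n
\]
is admissible. Moreover, there are $F\in L^2(u)$ and $G\in L^2(1/u)$ such that $\Delta(w,\La)=\infty$ for every admissible $w$ with $F\in L^2(w)$ and $G\in L^2(1/w)$.
\end{proposition}
\begin{proof}
{\em The induction.} Put $B_0=1$. By Lemma~\ref P we can choose successively $v_n\in\vv$, $P_n$ and $B_{n+1}$ with
\[
B_n\no{P_n}_{v_n}\le2^{-n},\qquad B_{n+1}=B_n\no{P_n}_2+1 .
\]
Let $\tau_n=\min_{j\le n}\inf v_j$. Take an arc $E_0$ of measure $\delta(v_0)$, and a continuous function $p_0=q_0$ of $L^2$-norm one that vanishes outside $E_0$.

At step $n\ge0$ we apply Lemma~\ref{step} to $v_n,P_n,p_n,q_n,E_n$, with parameters $M_n$ and $\eps_n$. We name its output
\[
k_n,\ h_{n+1},\ k'_n,\ h'_{n+1},\ E_{n+1},\ p_{n+1},\ q_{n+1},\ \phi_n,\ D_n .
\]
For $n\ge1$, let $d_n$ bound the degrees of $h_n$ and $h'_n$, and put $C_n=\no{h'_n}_\infty+\no{q_n}_\infty+1$. These numbers are known before step $n$. With $M_0=C_0=1$, the parameters are
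\[
M_n=M_{n-1}+n(2d_n+1),\qquad
\eps_n=\frac{100^{-n-1}\,\tau_{n+1}\,\delta(v_{n+1})}{B_{n+1}\max_{j\le n}C_j^2}.
\]
Items (iii) and (iv) give the bound on $|E_n|$ and, by induction,
\[
\no{p_n}_2\le B_n,\qquad\no{q_n}_2\le(3/4)^n,\qquad|\scal{p_n}{q_n}-1|\le1/99 .
\]
For $n\ge1$ the numbers $\scal{h_n}{h'_n}$ and $\scal{p_n}{q_n}$ differ by at most $\eps_{n-1}(B_n+2)\le3/100$. Hence
\begin{equation}\label{half}
|\scal{h_n}{h'_n}|\ge1/2 .
\end{equation}
Outside $E_{n+1}$ we have $u\ge\tau_n$. Since $\bigcap_nE_n$ is a null set,
\begin{equation}\label{inner}
\int_{E_{n+1}}\frac1u\le\sum_{j\ge n}\frac{\eps_j}{\tau_{j+1}}\le100^{-n}C_n^{-2}.
\end{equation}
In particular $u$ is admissible.

{\em The norms.} For $n\ge1$ set $a_n=h_n+k_n$ and $b_n=h'_n+k'_n$. By (ii) and (iii), the functions
\[
a_n-p_n\,(P_n\circ\phi_n)\qquad\text{and}\qquad b_n-q_n\,(Q\circ\phi_n)
\]
have $L^2$-norm at most $\eps_{n-1}+\eps_n\le2\cdot100^{-n}\tau_n$. Since $u\le1$, item (v) gives $\no{a_n}_u\le2^{1-n}$.

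The function $q_n$ vanishes outside $E_n$, and $u\ge(Q\circ\phi_n)^2/4$ on $E_n\setminus E_{n+1}$. So the part of $b_n$ outside $E_{n+1}$ has norm at most $2\no{q_n}_2+2\cdot100^{-n}$ in $L^2(1/u)$. By (ii) we have $|b_n|\le C_n$, so \eqref{inner} bounds the norm of the remaining part by $10^{-n}$. Thus $\no{b_n}_{1/u}\le3(3/4)^n$.

Consequently $F_N=\sum_{n\ge N}a_n$ converges in $L^2(u)$ and $G_N=\sum_{n\ge N}b_n$ converges in $L^2(1/u)$, with
\begin{equation}\label{small}
\int|F_NG_N|\le48\cdot2^{-N}.
\end{equation}
We take $F=F_1$ and $G=G_1$.

{\em The spectra.} Fix $N\ge10$ and put $f=F_N-h_N$ and $g=G_N-h'_N$. Then $f$ is the limit in $L^1$ of
\[
\sum_{n=N}^{m-1}(k_n+h_{n+1})+k_m ,
\]
and the spectrum of $k_m$ escapes to infinity. By (i), $\spec f$ avoids $[-3M_N,3M_N]$ and $\spec f+[-M_N,M_N]\subset\La$. The same holds for $g$ with $\Z\setminus\La$ in place of $\La$.

For $i=1,\dots,N$ let $l_i=i(2d_N+1)\le M_N$, $f_i=e_{l_i}f$ and $g_i=e_{l_i}g$. Then $\spec f_i\subset\La$ and $\spec g_i\subset\Z\setminus\La$, and these spectra avoid $[-2M_N,2M_N]$. That interval contains the spectra of $e_{l_i}h_N$ and $e_{l_i}h'_N$. Therefore
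\[
\scal{e_{l_i}F_N}{e_{l_j}G_N}=\scal{h_N}{h'_N}\,\delta_{ij}+\scal{f_i}{g_j}.
\]
By \eqref{small} the matrix on the left has norm at most $48N2^{-N}<1/2$. By \eqref{half} the matrix $(\scal{f_i}{g_j})$ is invertible.

The functions $f-F$ and $g-G$ are polynomials. So Lemma~\ref{pairs} gives $\Delta(w,\La)\ge N$ for every $w$ as in the statement, and $N$ is arbitrary.
\end{proof}

\subsection{Optimal conditions on the weight}
By Example~\ref{positive}, neither $w\in A_2$ nor boundedness of $1/w$ can be added to the next statement.

\begin{theorem}\label{main}
Let $\La$ be generic and let $\Phi:[1,\infty)\to[0,\infty)$ be increasing. There is a continuous admissible weight $w:\T\to[0,1]$ such that
\begin{itemize}
\item[{\rm (i)}] $\Delta(w,\La)=\infty$;
\item[{\rm (ii)}] $\int\Phi(1/w)<\infty$;
\item[{\rm (iii)}] $w\in A_p$ for every $p>2$.
\end{itemize}
\end{theorem}
\begin{proof}
We may assume that $\Phi(x)\ge x$. Apply Proposition~\ref{iterate} to the profiles
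\[
v_\tau(\theta)=\max\{|\cos(\theta/2)|,\tau\},\qquad0<\tau<1,
\]
with $\delta(v_\tau)=1/(2\Phi(\tau^{-2}))$. Then $\Phi(u^{-2})$ is integrable. So is $\Phi(c/u)$ for every $c\ge1$, because it is at most $\Phi(c^2)+\Phi(u^{-2})$. As $v_\tau(0)=1$, the weight $u$ is continuous outside the closed null set $Z=\bigcap_nE_n$.

We claim that $u^\beta\in A_p$ when $0<\beta<p-1$. On $[0,2\pi]$ the function $|\cos(\theta/2)|^\beta$ is comparable to $|\theta-\pi|^\beta$, so it satisfies the $A_p$ condition. Taking the maximum with a constant increases the $A_p$ constant by at most $1$. The derivative of a phase varies by a factor of at most $4$. Hence the condition holds uniformly on arcs contained in one of the periods that form the sets $D_n$. Any other arc meets each such period in segments containing an endpoint of the period. On these segments the mean of $u^{-\beta/(p-1)}$ is bounded in terms of $\beta/(p-1)<1$, and $u=1$ on the rest of the arc. Since $u\le1$, the claim follows.

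To obtain continuity on $Z$, choose numbers $0<r_n\le2^{-n}$ so small that
\[
\int_{\{{\rm dist}(\cdot,Z)\le r_n\}}\Big(\Phi(e^n/u)+e^n|G|^2/u\Big)\le2^{-n}.
\]
Let $\Gamma_n$ be the function given by Lemma~\ref{bmo} of the appendix for $r=r_n$. Put $\Gamma=\sum_{n\ge1}\Gamma_n$ and $w=ue^{-\Gamma}$. The function $\Gamma$ is continuous outside $Z$ and tends to $\infty$ at each point of $Z$, so $w$ is continuous.

At a point outside $Z$, either $w=u$, or $w\ge e^{-n}u$, where $n$ is the last index with $\Gamma_n\ne0$ at that point. By the choice of $r_n$, this gives (ii) and $G\in L^2(1/w)$. In particular $w$ is admissible. Also $F\in L^2(w)$, since $w\le u$. This proves (i).

The function $\Gamma$ is the sum of a bounded function and a function of arbitrarily small BMO norm. By the John--Nirenberg theorem, $e^{-t\Gamma}\in A_2$ for all $t>0$. Given $p>2$, take $1<\beta<p-1$ and $t=\beta/(\beta-1)$. Then $w=(u^\beta)^{1/\beta}(e^{-t\Gamma})^{1-1/\beta}$ is a geometric mean of two $A_p$ weights, which proves (iii).
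\end{proof}

The same construction decides which distribution functions force hereditary completeness.

\begin{theorem}\label{rearr}
For an admissible weight $w_*$, the two conditions below are equivalent.
\begin{itemize}
\item[{\rm (a)}] Every weight equimeasurable with $w_*$ is hereditarily complete.
\item[{\rm (b)}] Both $w_*$ and $1/w_*$ are essentially bounded.
\end{itemize}
If they fail, every generic set has infinite defect for some weight equimeasurable with $w_*$.
\end{theorem}
\begin{proof}
Example~\ref{positive} shows that (b) implies (a). Suppose that (b) fails, and let $\La$ be generic. Its complement is generic too, so by Lemma~\ref{pairs} we may assume that $1/w_*$ is unbounded.

The set $Y_\tau=\{\tau/2<w_*\le\tau\}$ has positive measure for infinitely many $\tau=2^{-j}$, $j\ge1$. For these $\tau$, let $v_\tau$ equal $\tau$ where $Q^2/4<\tau$, and $1$ elsewhere. This is a profile, and $\int1/v_\tau\ge c\,\tau^{-3/4}$ with an absolute constant $c>0$. Apply Proposition~\ref{iterate} with $\delta(v_\tau)=|Y_\tau|/4$. The weight $u$ takes only the value $1$ and the values $\tau$, with $|\{u=\tau\}|\le|Y_\tau|/2$ and $|\{u=1\}|\ge1/2$.

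Choose sets $Y'_\tau\subset Y_\tau$ with $|Y'_\tau|=|\{u=\tau\}|$. Choose also a set $B\subset\{u=1\}$ of positive measure on which $F$ and $G$ are bounded. For $C$ large, the set
\[
Y=\{w_*\notin[1/C,C]\}\setminus\textstyle\bigcup_\tau Y'_\tau
\]
has measure at most $|B|$. Shrink $B$ so that $|B|=|Y|$.

Measurable subsets of $\T$ of equal measure are isomorphic as measure spaces. Hence there is a measure preserving map $\pi$ of $\T$ that sends, up to null sets, $\{u=\tau\}$ onto $Y'_\tau$ and $B$ onto $Y$. The weight $w=w_*\circ\pi$ is equimeasurable with $w_*$ and comparable to $u$ outside $B$. So $F\in L^2(w)$ and $G\in L^2(1/w)$, and $\Delta(w,\La)=\infty$.
\end{proof}

\section{Examples}\label{secex}
We restate the results in two classical settings. The first example shows that the Parseval formula fails as soon as one factor leaves $L^2$, even when the integral converges absolutely and every term of the series is zero.

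\begin{example}
Let $\La$ be generic. There are $f\in\bigcap_{p<2}L^p$ and $g\in L^2$ with
\[
\spec f\subset\La,\qquad\spec g\subset\Z\setminus\La,\qquad fg\in L^1,\qquad\int f\overline g=1 .
\]
For each $1<p<\infty$, condition {\rm (c)} of Theorem~$\ref{duality}$ fails for $\La$.
\end{example}
\begin{proof}
Apply Theorem~\ref{main} with $\Phi(x)=e^x$, and then Lemma~\ref{pairs}. Since $w\le1$, we have $L^2(1/w)\subset L^2$. Since all positive powers of $1/w$ are integrable, $L^2(w)\subset L^p$ for $p<2$. The last claim follows from Theorem~\ref{duality}.
\end{proof}

In the second example, some random variables remain predictable when any finite part of the missing observations is deleted, but not when all of them are.

\begin{example}
Let $\La$ be generic. There is a stationary complex Gaussian sequence $(\xi_t)_{t\in\Z}$ with continuous spectral density and the following property. Write $\mathcal L(A)$ for the closed span of $\{\xi_t\mid t\in A\}$, and let $S$ run over finite sets. Then
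\[
\bigcap_{S\subset\Z}\mathcal L(\Z\setminus S)=\{0\},
\]
whereas $\mathcal L(\La)$ has infinite codimension in $\bigcap_{S\subset\Z\setminus\La}\mathcal L(\Z\setminus S)$.
\end{example}
\begin{proof}
Take the weight of Theorem~\ref{main} as spectral density, so that $\mathcal L(A)$ is identified with $H(A)$. For finite $S$, the annihilator of $H(\Z\setminus S)$ is spanned by the $e_t$ with $t\in S$. Hence $H(\Z\setminus S)=L^2_{\Z\setminus S}(w)$. The two intersections are therefore $\{0\}$ and $L^2_\La(w)$.
\end{proof}

\appendix
\section{Cut-off functions of small mean oscillation}
The BMO norm of $\varphi$ is the supremum, over all arcs $I$, of the mean on $I$ of $|\varphi-\varphi_I|$, where $\varphi_I$ is the mean of $\varphi$ on $I$. We use two standard facts. By the John--Nirenberg theorem \cite{gar}, $e^\varphi\in A_2$ whenever $\varphi$ is real and its BMO norm is below an absolute constant. By a theorem of Coifman and Rochberg \cite{cr}, there is an absolute constant $C$ such that $\log\mathcal M\varphi$ has BMO norm at most $C$ for every nonzero $\varphi\in L^1$. Here $\mathcal M$ is the Hardy--Littlewood maximal operator.

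The following consequence is well known, and we prove it for completeness.

\begin{lemma}\label{bmo}
Let $Z\subset\T$ be a nonempty closed null set and $r>0$. There is a continuous function $\T\to[0,1]$ of BMO norm at most $r$ that equals $1$ on $Z$ and vanishes at distance greater than $r$ from $Z$.
\end{lemma}
\begin{proof}
Let $O$ be the open $\eta$-neighbourhood of $Z$, where $\eta<r/3$, and put
\[
\varphi=\max\Big\{0,\ 1+\frac r{2C}\log\mathcal M1_O\Big\}.
\]
Then $0\le\varphi\le1$, $\varphi=1$ on $O$, and the BMO norm of $\varphi$ is at most $r$. We have $\mathcal M1_O(\theta)\le2\pi|O|/{\rm dist}(\theta,O)$, and $|O|\to0$ as $\eta\to0$. So for small $\eta$, the function $\varphi$ vanishes at distance greater than $r/3$ from $O$. Its convolution with a continuous probability density supported in $(-\eta,\eta)$ has the required properties.
\end{proof}

\end{document}
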